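\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{exam}[subsubsection]{Example}
\def\AA{\mathbb A}\def\GG{\mathbb G}\def\NN{\mathbb N}\def\PP{\mathbb P}
\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\dG{\widehat G}\def\dg{\widehat{\mathfrak g}}
\def\Ql{\overline{\mathbb Q}_\ell}\def\kbar{\overline k}
\def\Bun{\mathrm{Bun}}\def\Hk{\mathrm{Hk}}\def\Iso{\mathrm{Iso}}
\def\Ad{\mathrm{Ad}}\def\Aut{\mathrm{Aut}}\def\Hom{\mathrm{Hom}}
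\def\Fr{\mathrm{Frob}}\def\Ind{\mathrm{Ind}}
\def\ad{\mathrm{ad}}\def\der{\mathrm{der}}

\title{Conductors of rigid automorphic representations and local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Yun's conjecture on the Langlands parameters of weakly rigid automorphic data over global function fields. At each ramified place, the Artin conductor of the adjoint local system is given by the codimension of the level group. The two supplementary hypotheses of the conjecture are unnecessary. The main step is a local conductor inequality for all tempered representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper computes, one place at a time, the adjoint conductors of the local systems attached to rigid automorphic representations.

\subsection{The goal}\label{ss:goal}
Let $X$ be a smooth projective geometrically connected curve of genus $g_X$ over a finite field $k$, with function field $F$. As in \cite{Yun}, let $G$ be the quasi-split form of a split connected reductive group $\GG$ given by a pinned action of the Galois group $\Gamma$ of a tame cover $X'\to X$. Let $S$ be a finite set of places containing the branch locus, and let $j:U=X-S\hookrightarrow X$.

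A geometric automorphic datum prescribes a central character and, at each $x\in S$, a subgroup $K_x$ of the loop group $L_xG$ with a rank one character sheaf on it. The group $K_x$ has finite codimension in a parahoric subgroup. The datum is \emph{weakly rigid} if the space of automorphic forms of this type, on each component of the moduli of bundles, has bounded dimension as $k$ grows \cite[\S2.6--2.7]{Yun}. Put
\begin{equation}\label{eq:d}
d(K_x)=\dim\GG^{\der}-\dim(\GG^{\der})^{I_x}+2\dim\bigl(L_x^+G^{\der}:K_x\cap L_xG^{\der}\bigr).
\end{equation}
Here $I_x$ is the inertia group, $L^+_xG^{\der}$ is the special parahoric defined by the pinning, and the relative dimension is counted over the residue field. This is the invariant $d(\mathbf K_x^{\ad})$ of \cite[\S2.7.11]{Yun} at a geometric point over $x$.

Yun constructs the Hecke eigen local systems of a class of rigid data \cite[Theorem 4.4.2]{Yun}. For a representation $\pi$ typical for a weakly rigid datum, he makes two predictions about its local system $\cF_\pi$ \cite[Conjecture 4.1.2]{Yun}. First, $\cF_\pi$ is cohomologically rigid. Second, the Artin conductor $a_x(\Ad^{\der}\cF_\pi)$ equals $d(K_x)$, provided that $\Ad^{\der}\cF_\pi$ has no global sections and the generic stabilizers on the moduli stack are finite. Cohomological rigidity determines only the sum of the conductors, so the second prediction is the finer one.

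The conductor formula has been verified for particular families, for example in \cite{HNY,YunEpi}; see \cite{XY} for recent work on their wild monodromy. For euphotic data, \cite{JY} leaves both rigidity and the Swan conductor as open problems. F\ae rgeman \cite{Fa} proves a form of the first prediction for tame data over $\mathbb C$.

\subsection{Main results}

\begin{theorem}\label{th:main}
Let $\pi$ be typical for a weakly rigid geometric automorphic datum for $G$, and let $\cF_\pi$ be a local system attached to $\pi$ by V.~Lafforgue. Then:
\begin{enumerate}
\item $H^i(X_{\kbar},j_{!*}\Ad^{\der}\cF_\pi)=0$ for all $i$;
\item $a_x(\Ad^{\der}\cF_\pi)=d(K_x)$ for every $x\in S$.
\end{enumerate}
The same holds for the adjoint local systems constructed in \cite[Theorem 4.4.2]{Yun} from a datum defined over a finite field.
\end{theorem}

Thus the conjecture holds in its stated generality and without its two provisos. We do not address the separate expectation that strong rigidity corresponds to physical rigidity.

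Theorem \ref{th:main} is the equality case of two inequalities that need no rigidity. Let $G$ be semisimple, and let $\dg$ be the Lie algebra of the dual group $\dG$. For an irreducible representation $\tau$ of $G(F_x)$ with Genestier--Lafforgue parameter $r$, define
\begin{equation}\label{eq:a}
a(\tau)=\mathrm{Sw}(\Ad\,r)+\dim\dg-\#\{\text{eigenvalues of $\Fr_x$ on $\dg^{r(I_x)}$ of weight in }(-\tfrac12,\tfrac32)\}.
\end{equation}
Eigenvalues are counted with multiplicity. This is the adjoint Artin conductor, monodromy included, of any tempered Weil--Deligne parameter with semisimplification $r$. For the existence of such a parameter see \cite{GHS}; we use only the formula.

\begin{theorem}\label{th:local}
Let $G$ be a tamely ramified quasi-split semisimple group over $k((t))$. Let $K$ be a subgroup of finite codimension in a parahoric, and let $\chi$ be the character of $K(k)$ given by a rank one character sheaf on a finite-dimensional quotient of $K$. If an irreducible tempered representation $\tau$ has a nonzero $(K(k),\chi)$-eigenvector, then $a(\tau)\le d(K)$.
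\end{theorem}

Equality holds for the Steinberg representation and an Iwahori subgroup. The inequality is what the Plancherel formula conjectured in \cite{HII} suggests.

Call a datum \emph{cuspidal} if its relevant points lie in a quasi-compact substack. Precise definitions are in \S\ref{ss:data} and \S\ref{ss:sht}.

\begin{theorem}\label{th:cusp}
Consider a cuspidal datum for a semisimple group, with moduli stack of dimension $d$. There is a finite extension $k_0/k$ such that every parameter $\sigma$ of the datum over a finite field containing $k_0$ satisfies
\[
\dim H^1(X_{\kbar},j_{!*}\Ad\,\sigma)\le 2d,\qquad a_x(\Ad\,\sigma)\le d(K_x)\quad(x\in S).
\]
\end{theorem}

\subsubsection{The method}
In \S\ref{s:cusp} we show that, for a cuspidal datum, the two direct images along the diagonal agree. It follows that the $(d+1)$st power of any degree two class acts by zero on automorphic sheaves. The compactification we use is a variant of the one of Drinfeld, Lafforgue and Vinberg, studied without level structure in \cite{Sch,JW,Chen}.

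In \S\ref{s:Hk} we take finite differences of this vanishing along Hecke modifications, and obtain the bound on $H^1$. The two-leg identity used there is a form of the commutator relation in Z.~Wang's work on the unramified adjoint $L$-function \cite[Propositions 2.3 and 2.6]{ZW}, which builds on \cite{LW}. We give a direct proof.

In \S\ref{s:cond} we isolate one place by approximating a tempered representation at many places of an auxiliary curve. This combines the limit argument of \cite{BLS} with the use of Poincar\'e series and purity in \cite{GHS}. We then show that the local components of a cuspidal datum are almost tempered. Combining cleanness with a tensor power argument for such a purpose is an idea of Sawin and Templier \cite{ST}. Rigidity enters only in \S\ref{s:rigid}.

\subsubsection{Examples}
Let $G$ be semisimple, and let $P$ be a parahoric with pro-unipotent radical $P^+$ and reductive quotient $L_P$. Then $d(P)=\dim\GG-\dim L_P$ and $d(P^+)=\dim\GG+\dim L_P$. By Theorem \ref{th:main}, these are the adjoint conductors at any place where a weakly rigid datum has level $P$ or $P^+$. They do not depend on the character, nor on whether the local component is square integrable.

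\subsubsection{Conventions}
We fix $\Ql\cong\mathbb C$ and use it to define weights. Geometric statements and cohomology are over $\kbar$. We omit Tate twists when Frobenius plays no role, and we ignore nilpotent thickenings. For weights, the trace formula and the decomposition theorem on stacks, see \cite{Sun1,Sun2}. Until \S\ref{ss:reduction}, the group $G$ is semisimple.

\section{Cuspidal automorphic data}\label{s:cusp}

After fixing notation in \S\ref{ss:data}, we study constant terms in \S\ref{ss:ct} and compactify Hecke correspondences in \S\ref{ss:comp}. The main result is Theorem \ref{th:clean}.

\subsection{Data and automorphic sheaves}\label{ss:data}

\begin{defn}
A \emph{datum} consists of:
\begin{itemize}
\item a product $K=\prod_{x\in S}K_x$ of connected subgroups of finite codimension in parahorics;
\item a finite group $Z_0$ of central sections of $G$ over $U_{\kbar}$, defined over $k$ and contained diagonally in $K$;
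\item a rank one character sheaf $\cK$ on $L=K/Z_0K^+$, where $K^+\subset K$ is a product of deep Moy--Prasad subgroups of these parahorics.
\end{itemize}
\end{defn}

The group $Z_0$ is needed only for the passage to reductive groups. Adding a place with $K_x=L_x^+G$ changes nothing, so we assume $S\ne\varnothing$.

The group $L$ acts on the stack $\Bun^+$ of bundles with level $K^+$. Let $\chi$ be the trace function of $\cK$, and let $C(k)$ be the space of $(L(k),\chi)$-eigenfunctions on $\Bun^+(k)$. A point $E$ of $[\Bun^+/L]$ has stabilizer $A_E=\Aut(E)/Z_0$. It is \emph{relevant} if $\cK$ is trivial on $A_E^\circ$. The datum is \emph{cuspidal} if the relevant points lie in a quasi-compact substack, and \emph{rigid} if there are finitely many of them.

The sheaf $\cK$ comes from a connected central cover $\widetilde L\to L$ with finite constant kernel $C$, and a character $\psi$ of $C$ \cite[Appendix A]{Yun}. Put $\cY=[\Bun^+/\widetilde L]$. This stack is smooth with affine diagonal $\Delta_\cY$. By \cite[Lemma 2.7.12(1)]{Yun}, its dimension $d$ satisfies
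\begin{equation}\label{eq:dim}
2d=(2g_X-2)\dim\GG+\sum_{x\in S}\deg(x)\,d(K_x).
\end{equation}
A complex on $\cY$ is \emph{twisted} if $C$ acts by $\psi$ or by $\psi^{-1}$. Twisted complexes vanish at irrelevant points. For a complex $M$ on $T\times\cY^2$, let $M_\psi$ be the summand on which $C\times C$ acts by $(\psi^{-1},\psi)$. We call such summands \emph{kernels} over $T$. The unit for their $!$-convolution $\circ$ is
\[
\cD=(\Delta_{\cY,!}\Ql)_\psi .
\]

\subsection{Cuspidal complexes}\label{ss:ct}
In \S\ref{ss:ct} and \S\ref{ss:comp} we work over $\kbar$ and take $X'$ connected. In adelic formulas, level groups include the factors $G(\mathcal O_v)$ for $v\notin S$.

Let $D=nS$ be so large that the congruence subgroup $K_D$ lies in $K^+$. The stack $\cY_D$ of level $K_D$ classifies $\Gamma$-equivariant $\GG$-bundles on $X'$, equivariantly trivialized over $D$. The map $\cY_D\to\cY$ is smooth and surjective.

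Let $P$ be a proper parabolic with unipotent radical $N$. An element $g\in G(\AA)$ defines a point of $\cY_D$ with a $P$-reduction $E_P$. Consider the stack
\[
\cN_g=N(F)\backslash N(\AA)/(N(\AA)\cap gK_Dg^{-1}),
\]
which maps to $\cY_D$ by $n\mapsto ng$. It classifies equivariant $N_{E_P}$-torsors trivialized over $D$. It is also the fiber through $E_P$ of the map that remembers the Levi bundle and the level structure modulo $N$.

A complex $B$ on $\cY_D$ is \emph{cuspidal} if $H_c^*(\cN_g,B)=0$ for all $P$ and $g$. Shrinking the level replaces $\cN_g$ by an iterated affine space bundle over it, so cuspidality does not depend on the level. It is preserved by right translation and, by base change, by $!$-direct image to a lower level. Hence it is preserved by the Hecke correspondences of double cosets at $S$.

\begin{lemma}\label{l:harder}
There is a quasi-compact open $\cU\subset\cY_D$ such that every point outside $\cU$ has a proper parabolic reduction for which $\cN_g$ has only one point. In particular, cuspidal complexes vanish outside $\cU$.
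\end{lemma}
\begin{proof}
This is the usual argument of reduction theory. The canonical reduction \cite{Beh} of an equivariant bundle is equivariant. Outside a large quasi-compact set, its slope is large on some $\Gamma$-orbit of simple roots. Let $P$ be the parabolic obtained by omitting this orbit. Semistable Levi bundles are bounded modulo central twists. So the unipotent group scheme on $X$ whose torsors form $\cN_g$ is filtered by vector bundles of large minimal slope, and these have no $H^1$.
\end{proof}

\begin{exam}\label{ex:Kl}
Let $Z_0=1$, and suppose that $G$ splits at some $w\in S$. Suppose that $K_w=I^+$ is the pro-unipotent radical of an Iwahori, with the Artin--Schreier sheaf of a functional that is nonzero on every simple affine root group. Then the datum is cuspidal.

Indeed, a nonzero coweight is positive on the gradient of some simple affine root. By the Iwasawa decomposition, every conjugate of $N(F_w)$ therefore meets $I^+$ in a group containing a $\GG_a$ on which $\cK$ is nontrivial. At a point outside $\cU$, the vanishing of $H^1$ above lifts this $\GG_a$ to a group of automorphisms, trivial along the rest of $D$, with connected kernel. So the point is irrelevant.
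\end{exam}

\begin{lemma}\label{l:cusp}
For a cuspidal datum:
\begin{enumerate}
\item twisted complexes pull back to cuspidal complexes on $\cY_D$;
\item if $E$ is relevant, then $A_E^\circ$ is unipotent.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda$ be a nontrivial cocharacter of $G$ over $F$, with parabolic $P$. Let $g\in G(\AA)$, choose $v\notin S$, and put $a=\lambda(t_v)^{-m}$. A faithful representation gives a vector bundle attached to $ag$, filtered by the weights of $\lambda$. For $m\gg0$ this is part of its Harder--Narasimhan filtration, and the gaps grow with $m$. So $ag$ is irrelevant and $\Aut(ag)\subset P(F)$.

(1) Form $\cN_g$ at level $K^+$. For $\gamma\in\Aut(ag)$, the element $\gamma'=a^{-1}\gamma a$ lies in $P(\AA)\cap gKg^{-1}$ and is congruent to $\gamma$ modulo $N(\AA)$. Thus $n\mapsto\gamma n\gamma'^{-1}$ defines an action of $A_{ag}$ on $\cN_g$. The map $\cN_g\to\Bun^+$ is equivariant through $A_{ag}\to L$. The cohomology of a twisted complex on $\cN_g$ is therefore equivariant for the connected group $A_{ag}^\circ$ against a nontrivial character sheaf. Hence it vanishes.

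(2) Otherwise, take $g$ representing $E$ and a nontrivial $\lambda:\GG_m\to\Aut(g)$. It also maps to $A=A_{ag}^\circ$. Since $\Aut(ag)\subset P(F)$, conjugation by $\lambda$ extends to a map $\AA^1\times A\to A$ contracting $A$ onto the centralizer $A^\lambda$. A character sheaf is invariant under conjugation, so $\cK|_A$ is pulled back from $A^\lambda$. But $A^\lambda$ is connected and commutes with $a$, so it lies in $A_E^\circ$. Thus $ag$ is relevant, a contradiction.
\end{proof}

The space $C(k)$ is spanned by trace functions of twisted complexes, namely the isotypic parts of $i_!\Ql$ for $k$-points $i$ of $\cY$. For a cuspidal datum it is thus a finite-dimensional space of cusp forms.

\subsection{Compactified Hecke correspondences}\label{ss:comp}
Let $I$ be a finite set. Let $\Iso$ classify $(z,E,E',\phi)$, where $z\in X^I$, the bundles $E,E'$ are in $\cY_D$, and $\phi$ is an isomorphism of the adjoint bundles over $U-z$. Write $h:\Iso\to X^I\times\cY_D^2$. The same definition works with $\cY$ in place of $\cY_D$. We consider only complexes on whose support $\phi$ has bounded poles.

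\subsubsection{The compactification}
We recall some facts about the wonderful compactification $\overline G$ of $\GG^{\ad}$ \cite[\S6.1]{BK}. The maximal torus of $\GG^{\ad}$ is dense in an affine space $\AA^r\subset\overline G$ whose coordinates are the simple roots. The action map $\GG\times\GG\times\AA^r\to\overline G$ is smooth and surjective.

For a nonempty set $J$ of simple roots, let $\overline G_J$ be the intersection of the corresponding boundary divisors. Let $\PP_J$ be the parabolic obtained by omitting $J$, with unipotent radical $\NN_J$. There is a map $\overline G_J\to\GG/\PP_J$, invariant for the left copy of $\GG$ and equivariant for the right copy. Its fiber over the base point contains $\AA^r\cap\overline G_J$ and is fixed pointwise by $\NN_J$.

Choose a $\Gamma$-stable very ample effective divisor whose support is the boundary. It gives an embedding $\overline G\subset\PP(\mathsf V)$ and an invariant linear form $\delta$ on $\mathsf V$. The group $\GG^{\ad}$ is the locus $\delta=1$ in the affine cone over $\overline G$.

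Fix a large $m$. Let $\overline{\Iso}$ classify $(z,E,E',\phi)$, where $\phi$ is a nonzero $\Gamma$-invariant section of $\mathsf V_{E,E'}(m(S+\sum z_i))$ up to scalars, such that $\phi$ takes values in the cone and $\delta(\phi)$ is constant. The map $\bar h:\overline{\Iso}\to X^I\times\cY_D^2$ is projective. The open locus $\delta(\phi)\ne0$ is a bounded part of $\Iso$, and it is affine over the base. We call its complement the \emph{boundary}.

\subsubsection{Invariant complexes}
Let $\NN$ be the standard maximal unipotent subgroup. The map $(\tau,n)\mapsto\tau n\tau^{-1}$ extends to a morphism $\AA^r\times\NN\to\NN$, written $n^\tau$. By density, the pair $(n^\tau,n)$ fixes every point of the cone over $\tau$.

Fix $y\in X'$ over $U$. For $l\le\infty$, let $\cZ_l$ classify points of $\overline{\Iso}$ with legs away from $y$ and $\phi(y)\ne0$, together with trivializations of $E$ and $E'$ to order $l$ at $y$ in which $[\phi]$ lies in $\AA^r$. For finite $l$, this stack is smooth and surjective over that open locus of $\overline{\Iso}$.

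Given a morphism $\nu:\AA^s\to L_y\NN$, reglue $E$ by $\nu$ and $E'$ by $\nu^{[\phi]}$ along the $\Gamma$-orbit of $y$. The expression of $\phi$ in the trivializations does not change. We obtain an automorphism of $\AA^s\times\cZ_\infty$. For large $l$, its composite with the projection to $\overline{\Iso}$ descends to a morphism
\[
\rho_\nu:\AA^s\times\cZ_l\longrightarrow\overline{\Iso}.
\]
This morphism is smooth, because the projection from $\cZ_\infty$ is pro-smooth.

A complex $\Phi$ is \emph{invariant} if $\rho_\nu^*\Phi$ is pulled back from $\cZ_l$ for all $y$ and $\nu$. Invariance is preserved by cones, perverse truncations and perverse subquotients. The regluing changes neither the legs nor the generic value of $\phi$. So, by smooth base change, invariance is also preserved by restriction to, and by either extension from, a locally closed substack defined by conditions on these. A complex on the version of $\Iso$ over $\cY^2$ is invariant if its pullback is.

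\begin{exam}\label{ex:inv}
Let $\Hk_I\to U^I\times\cY^2$ be the usual Hecke stack; for $I=\varnothing$ this map is $\Delta_\cY$. Since $\GG\to\GG^{\ad}$ is finite, the map $\Hk_I\to\Iso|_{U^I}$ is finite on bounded parts. The regluing lifts to $\Hk_I$ and changes nothing near $S\cup z$. So direct images of Satake sheaves are invariant. For the same reason, so is the $!$-direct image of the constant sheaf on the correspondence of a $K_D$-double coset at $S$.
\end{exam}

Call a complex $M$ on $X^I\times\cU\times\cU$ \emph{negligible} if, for every cuspidal $B$ on the first copy of $\cU$, the $!$-direct image of $M\otimes B$ along that copy vanishes. This property passes to cones and direct summands.

\begin{prop}\label{p:boundary}
Let $\Phi$ be a mixed invariant complex on $\Iso$. Over $X^I\times\cU^2$, all simple perverse constituents of the cone of $h_!\Phi\to h_*\Phi$ are negligible.
\end{prop}
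\begin{proof}
The cone is $\bar h_*$ of a mixed invariant complex on the boundary. That complex is built from shifts of pure invariant perverse sheaves. By the decomposition theorem, it suffices to show that $\bar h_*\Psi$ is negligible for every invariant $\Psi$ on the boundary.

At a boundary point, $\phi$ lies in the cone over $\overline G_J$ for some $\Gamma$-orbit $J$. By d\'evissage we may fix $J$. Then $\phi$ defines a generic $\PP_J$-reduction of $E$, which extends to an equivariant reduction $E_P$. In a family, the reduction is defined away from the zeros of $\phi$. Its degree is constructible and semicontinuous, and it extends over the whole curve along any trait on which the degree is constant. Hence the loci of constant degree are locally closed. Each is universally homeomorphic to the stack $\mathcal B$ of its points equipped with a compatible reduction $E_P$.

Since $\NN_J$ fixes the fiber over the base point, $\phi$ depends on $E_P$ only through the Levi bundle. So $\mathcal B$ fibers over the stack that records $z$, $E'$, $\phi$, the Levi bundle and the level structure modulo $\NN_J$. The fibers are the stacks $\cN_g$. By the definition of cuspidality, it remains to show that $\Psi$ has constant cohomology sheaves on each fiber.

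Choose $y$ away from the legs with $\phi(y)\ne0$, and lift a point of the fiber to $\cZ_\infty$. Then $[\phi]$ lies in $\AA^r\cap\overline G_J$. So the trivialization of $E$ comes from one of $E_P$, and $n^{[\phi]}=1$ for $n\in L_y\NN_J$. Take a large bounded subgroup $N'\supset L_y^+\NN_J$ of $L_y\NN_J$. As in Lemma \ref{l:harder}, the affine space $Q=N'/L_y^+\NN_J$ is a torsor over $\cN_g$ under a connected unipotent group. Choose a section $\nu:Q\to N'$. The map $Q\to\cN_g\to\overline{\Iso}$ is the restriction of $\rho_\nu$ to our point. Hence $\Psi$ is constant on $Q$, and therefore on $\cN_g$.
\end{proof}

\subsection{The diagonal}

\begin{theorem}\label{th:clean}
Let the datum be cuspidal, and let $\Phi$ be a mixed invariant complex on $\Iso$ over $X^I\times\cY^2$. Then $(h_!\Phi)_\psi\to(h_*\Phi)_\psi$ is an isomorphism. In particular, $(h_!\Phi)_\psi$ is pure if $\Phi$ is pure.
\end{theorem}
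\begin{proof}
Let $M$ be the cone. Its pullback to level $D$ vanishes outside $X^I\times\cU^2$ by Lemmas \ref{l:harder} and \ref{l:cusp}, and it is negligible by Proposition \ref{p:boundary}. For a point $i$ of $\cY$, let $B$ be the pullback of the $\psi$-part of $i_!\Ql$, which is cuspidal. Integrating $M\otimes B$ gives $i^*M$ tensored with the compactly supported cohomology of a fiber of $\cY_D\to\cY$. So $i^*M=0$ for every $i$.
\end{proof}

\begin{cor}\label{c:ext}
For a cuspidal datum, $\Hom(\cD,\cD[i])=0$ for $i>2d$. If the datum is rigid and has a relevant point, then $d=0$.
\end{cor}
\begin{proof}
By the theorem, $\cD=(\Delta_{\cY,*}\Ql)_\psi$. Adjunction and duality give
\[
\Hom(\cD,\cD[i])=\Hom(\Delta_\cY^*\cD,\Ql[i])=H_c^{2d-i}(\cY,\Delta_\cY^*\cD)^\vee .
\]
The stalk of $\Delta_\cY^*\cD$ vanishes at irrelevant points. At a relevant point with stabilizer $A$, it is a nonzero summand of $H_c^*(A)$. By Lemma \ref{l:cusp}(2) it lies in degree $2\dim A$, and $H^*_c(\mathbb BA,-)$ moves it to degree $0$.

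Stratify a quasi-compact open containing the support by gerbes over varieties. The $!$-direct images to these varieties lie in degree $0$. So $H_c^n(\cY,\Delta_\cY^*\cD)=0$ for $n<0$, and in the rigid case for all $n\ne0$. The identity of $\cD$ gives a nonzero class for $n=2d$, which proves the second assertion.
\end{proof}

\section{Hecke operators and the determinant line bundle}\label{s:Hk}

The datum is cuspidal throughout this section. In \S\ref{ss:pf} we turn Corollary \ref{c:ext} into a relation among diagonal classes. In \S\ref{ss:sht} we transfer this relation to Langlands parameters. The main result is Proposition \ref{p:H1}.

\subsection{A relation among diagonals}\label{ss:pf}
Let $H=\dG^{\ad}\rtimes\Gamma$. For a representation $W$ of $H^I$, let $\cS_W$ be the Satake sheaf on $\Hk_I$ \cite{MV}, \cite[\S12]{VL}. Let $\cD_W$ be the $\psi$-part of its $!$-direct image, a kernel over $U^I$.

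Choose a faithful representation of $\GG^{\ad}\rtimes\Gamma$, and $K$-stable lattices at $S$. The determinant of cohomology of the associated vector bundle on $X$ is a line bundle $\cL$ on $\cY$. The weights $\xi$ of the representation define a positive definite form $\kappa(\mu,\mu')=\sum_\xi\langle\xi,\mu\rangle\langle\xi,\mu'\rangle$ on coweights. It extends to an invariant symmetric tensor $\Omega\in\dg\otimes\dg$.

For $J\subset I$, the sheaf $\cS_W$ is the direct image of a sheaf on the stack of chains $E\dashrightarrow E_J\dashrightarrow E'$ in which the legs in $J$ come first. So $c_1(\cL_{E_J})$ gives a map
\[
e_J:\cS_W\to\cS_W[2].
\]
Let $Z\subset U^I$ be a diagonal of codimension $n$, and let $\alpha$ be an endomorphism of $\cS_W|_Z$. We write $[Z]\alpha:\cS_W\to\cS_W[2n]$ for the composite of restriction, $\alpha$, and the Gysin map.

\begin{lemma}\label{l:casimir}
Let $W=V_1\boxtimes V_2$, and let $\Delta\subset U^2$ be the diagonal. Then
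\[
e_{\{1,2\}}-e_{\{1\}}-e_{\{2\}}+e_\varnothing=[\Delta]\Omega .
\]
More precisely, the left side has a canonical lift to a class supported on $\Delta$, and this lift is $\Omega$.
\end{lemma}
\begin{proof}
Call the left side $\theta$. The fiber product of the two convolution stacks classifies pairs of factorizations, through $E_1$ and through $E_2$. The identification of the two direct images is a cohomological correspondence on this fiber product. The map $\theta$ is its product with the Chern class of $\cL_E\otimes\cL_{E'}\otimes\cL_{E_1}^{-1}\otimes\cL_{E_2}^{-1}$. This line bundle is canonically trivial off $\Delta$, which gives the lift.

The construction depends only on the formal neighborhood of the legs, so it comes from the local Hecke stack. There $\cS_W$ is locally acyclic over $U^2$, so degree two classes supported on $\Delta$ are endomorphisms of $\cS_W|_\Delta$. Thus $\theta=[\Delta]\Omega'$ for some $\Omega'\in\mathrm{End}_{\dG}(V_1\otimes V_2)$ whose formation is \'etale local. To compute $\Omega'$, we may assume that $G$ is split and work on the Beilinson--Drinfeld Grassmannian of a complete curve $X$.

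Apply the constant term functor to the torus. By \cite[\S3 and \S6]{MV}, the result is, up to shifts, the direct sum of the constant sheaves $V_1(\mu_1)\otimes V_2(\mu_2)$ on the irreducible components $X^2_{\mu_1,\mu_2}$ of the Grassmannian of the torus. The semi-infinite strata of either convolution Grassmannian filter this sum with the same graded pieces. There are no maps between different pieces, so the filtration is by partial sums.

Each $e_J$ respects one of these filtrations. Its diagonal block at $(\mu_1,\mu_2)$ is therefore the Chern class of $\cL$ for the torus bundle $\mathcal O(\sum_{i\in J}\mu_iz_i)$. The second difference of $\det R\Gamma$ for the line bundles $\mathcal O(az_1)$ and $\mathcal O(bz_2)$ is $\mathcal O(ab\Delta)$. So the block of $\theta$ is $\kappa(\mu_1,\mu_2)[\Delta]$. Since $[\Delta]\ne0$ in $H^2(X^2)$, the operators $\Omega'$ and $\Omega$ have the same diagonal blocks.

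We may take $V_1$ irreducible. View $\Omega'-\Omega$ as an equivariant map $V_1\otimes V_1^*\to\mathrm{End}(V_2)$. It kills the product of a highest and a lowest weight vector. This product generates $V_1\otimes V_1^*$, so $\Omega'=\Omega$.
\end{proof}

\begin{prop}\label{p:pf}
Suppose that $\cD\neq0$. Let $n=d+1$, $|I|=2n$ and $W=V^{\boxtimes I}$. For a partition $\mathsf p$ of $I$ into pairs, let $\Delta_{\mathsf p}\subset U^I$ be the corresponding diagonal, and put $\Omega_{\mathsf p}=\prod_{\{i,i'\}\in\mathsf p}\Omega_{ii'}$. Then $\sum_{\mathsf p}[\Delta_{\mathsf p}]\Omega_{\mathsf p}=0$ on $\cD_W$.
\end{prop}
\begin{proof}
For every $J$ we have $\cD_W=\cD_{V^{\boxtimes J}}\circ\cD\circ\cD_{V^{\boxtimes(I-J)}}$, and $e_J$ is induced by $c_1(\cL)$ on the middle factor. So $e_J^n=0$ on $\cD_W$, by Corollary \ref{c:ext}.

For $i,i'\notin J$, apply Lemma \ref{l:casimir} to the middle step of the convolution with legs $J$, then $\{i,i'\}$, then the rest. It shows that the second difference of $J\mapsto e_J$ in $i,i'$ is $\theta_{ii'}=[\Delta_{ii'}]\Omega_{ii'}$, independently of $J$. Hence
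\[
e_J=e_\varnothing+\sum_{i\in J}(e_{\{i\}}-e_\varnothing)+\sum_{\{i,i'\}\subset J}\theta_{ii'}.
\]
Expand $\sum_J(-1)^{|J|}e_J^n$. A monomial survives only if it involves all $2n$ indices, so only products of $\theta_{ii'}$ over disjoint pairs survive. Their diagonals are transverse, and the sum equals $n!\sum_{\mathsf p}[\Delta_{\mathsf p}]\Omega_{\mathsf p}$.
\end{proof}

\subsection{Passage to Langlands parameters}\label{ss:sht}
Restrict $\cD_W$ to the graph of Frobenius in $\cY^2$, and take the $!$-direct image to $U^I$. Call the resulting constructible complex $\cH_W$. By Lang's theorem, it is the $\chi$-isotypic part of the compactly supported cohomology of shtukas of level $K^+$. For trivial $W$ it is the constant sheaf $C(k)$. We use the following facts.
\begin{enumerate}
\item[(a)] The $\cH_W$ are functorial in $W$, are compatible with fusion, and carry partial Frobenius isomorphisms. Over $(U-v)^I$ they carry an action of the spherical Hecke algebra at $v$, which commutes with these structures \cite{VL}.
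\item[(b)] Their cohomology sheaves are lisse and come from representations of $\mathrm{Weil}(U)^I$ \cite{Xue}.
\item[(c)] Let $v$ split in $X'$, and let $W=\boxtimes V_i$. Then $\Fr_v$ in the $i$th factor is killed by the characteristic polynomial on $V_i$, with coefficients viewed as Hecke operators \cite[Propositions 6.2, 7.1 and \S12]{VL}.
\item[(d)] A joint eigenvector $f\in C(k)$ of the excursion operators determines a semisimple $\sigma:\pi_1(U)\to{}^LG(\Ql)$. It is a parameter of each irreducible cuspidal representation in the representation generated by $f$ \cite[\S11--12]{VL}.
\end{enumerate}
We call such a $\sigma$ a \emph{parameter of the datum}, and we put $h^i(\sigma)=\dim H^i(X,j_{!*}\Ad\,\sigma)$. The Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}\label{eq:GOS}
h^1(\sigma)-2h^0(\sigma)=(2g_X-2)\dim\GG+\sum_{x\in S}\deg(x)\,a_x(\Ad\,\sigma).
\end{equation}

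Fix $u\in U(\kbar)$ with a lift to $X'$, and put $\Pi=\pi_1(U_{\kbar},u)$. Let $H_W$ be the fiber of $\cH^0_W$ at $(u,\dots,u)$. It is functorial for maps of the restriction of $W$ to the diagonal $\dG$.

\begin{lemma}\label{l:transfer}
For $f$ and $\sigma$ as in \textup{(d)}, there are subspaces $R_W\subset H_W$ and linear maps $R_W\to W$, with $f\in R_{\mathbf 1}$ mapping to $1$. They are compatible with $\dG$-maps, with fusion, and with $\Pi^I$, which acts on $W$ through $\sigma$.
\end{lemma}
\begin{proof}
Let $\mathcal O$ be the coordinate ring of the scheme of abstract homomorphisms $\Pi\to H$ over $\Gamma$. Drinfeld's construction \cite[\S6]{LZ} is a formal consequence of (a) and (b). It gives a $\dG$-equivariant $\mathcal O$-module $M$ with $H_W=(M\otimes W)^{\dG}$. The group $\Pi^I$ acts through the universal homomorphism, and $\mathcal O^{\dG}$ acts by excursion operators.

The annihilator of $f$ is an invariant ideal whose invariant elements vanish at $\sigma|_\Pi$. The orbit of $\sigma|_\Pi$ is closed, by semisimplicity. So the whole ideal vanishes there. Take $R_W=(\mathcal Of\otimes W)^{\dG}$ and evaluate at $\sigma|_\Pi$.
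\end{proof}

\begin{prop}\label{p:H1}
Let $\sigma$ be a parameter of the datum. Suppose that the weights of $\Ad\,\sigma(\Fr_v)$ lie in $(-\frac12,\frac12)$ for some $v\in U$ that splits in $X'$. Then $h^1(\sigma)\le2d$.
\end{prop}
\begin{proof}
Take $n$ and $I$ as in Proposition \ref{p:pf}, with $V=\dg$. Convolve that relation over $U^I$ with the kernel of $(V^*)^{\boxtimes I}$. In each leg, precompose with $\mathbf 1\to V\otimes V^*$, and postcompose with an equivariant left inverse of $\ad:\dg\to V\otimes V^*$. Passing to shtukas gives
\begin{equation}\label{eq:pf}
\sum_{\mathsf p}[\Delta_{\mathsf p}]f_{\mathsf p}=0\quad\text{in }H^{2n}(U^I,\cH_W),\qquad W=\dg^{\boxtimes I}.
\end{equation}
Here $f_{\mathsf p}$ is the section over $\Delta_{\mathsf p}$ created from $f$ by $\Omega^{\otimes n}$.

Put $U_0=U-v$. Let $\cH$ be the summand of $\cH_W|_{U_0^I}$ on which the Hecke operators at $v$ have the same generalized eigenvalues as on $f$. By (b), its cohomology sheaves $\cH^b$ are extensions of external products of irreducible Weil sheaves on $U$. These factors are pure \cite[Th\'eor\`eme VII.6]{LL}, and by (c) their weights lie in $(-\frac12,\frac12)$. This has two consequences.

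First, \eqref{eq:pf} already holds in $H^{2n}(U_0^I,\tau_{\le0}\cH)=H^{2n}(U_0^I,\cH^0)$, where its left side is defined. Indeed, the kernel of the map from this group to $H^{2n}(U_0^I,\cH)$ is the image of $H^{2n-1}(U_0^I,\tau_{\ge1}\cH)$. Each K\"unneth term contributing to the latter has a factor $H^0(U_0,-)$, on which the corresponding partial Frobenius has weight less than $\frac12$. Each term of $H^{2n}(U_0^I,\cH^0)$ has only factors $H^1(U_0,-)$, whose weights exceed $\frac12$ by \cite[3.3.5]{De}. So the kernel is zero.

Second, $\cH^0$ is semisimple for each copy of $\Pi$, by \cite[3.4.1]{De}, since distinct weights do not differ by integers. It is thus semisimple for $\Pi^I$. So the local system defined by $R_W$, which contains the $f_{\mathsf p}$, is a direct summand.

By Lemma \ref{l:transfer}, we conclude that $\sum_{\mathsf p}[\Delta_{\mathsf p}]\Omega^{\otimes n}$ vanishes in
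\[
H^{2n}(U_0^I,(\Ad\,\sigma)^{\boxtimes I})=H^1(U_0,\Ad\,\sigma)^{\otimes 2n}.
\]
By the Koszul sign rule, $\omega=[\Delta]\Omega$ is an alternating tensor, and the vanishing class is a nonzero multiple of $\omega^{\wedge n}$. Under Poincar\'e duality, $\omega$ is the natural map $H^1_c(U_0,\Ad\,\sigma)\to H^1(U_0,\Ad\,\sigma)$, whose rank is $h^1(\sigma)$. Hence $h^1(\sigma)\le2n-2$.
\end{proof}

\section{Conductors of local systems}\label{s:cond}

In \S\ref{ss:weights} we read off conductors from semisimple local parameters. We prove Theorem \ref{th:local} in \S\ref{ss:temp} and Theorem \ref{th:cusp} in \S\ref{ss:almost}.

\subsection{Conductors and weights}\label{ss:weights}
The Genestier--Lafforgue parameter of a local component of a cuspidal representation is the semisimplified restriction of its global parameter \cite{GL}. These local parameters are compatible with normalized parabolic induction and with unramified twists; see also \cite[Theorem I.9.6]{FS} and \cite{LH}. Call an unramified character of a Levi subgroup \emph{small} if its parameter acts on $\dg$ with weights in $(-\frac14,\frac14)$.

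\begin{lemma}\label{l:weights}
Let $\pi$ be cuspidal with parameter $\sigma$. Suppose that the weights of $\Ad\,\sigma(\Fr_v)$ lie in $(-\frac14,\frac14)$ at one unramified place $v$. If the cuspidal support of $\tau$ is a small twist of that of $\pi_x$, then $a_x(\Ad\,\sigma)=a(\tau)$.
\end{lemma}
\begin{proof}
Each irreducible summand of $\Ad\,\sigma$ is pure of some weight $\beta$ with $|\beta|<\frac14$. By \cite[1.8.4]{De}, the $i$th graded piece of its monodromy filtration at $x$ has weight $\beta+i$. On the part where inertia is unipotent, the number of Jordan blocks is $\dim\mathrm{gr}_0+\dim\mathrm{gr}_1$. So the last term of \eqref{eq:a} counts the inertia invariants, and $a_x(\Ad\,\sigma)=a(\pi_x)$. A small twist does not change the action of inertia, and it moves no weight across $-\frac12$ or $\frac32$.
\end{proof}

\subsection{Tempered representations}\label{ss:temp}

\begin{proof}[Proof of Theorem \ref{th:local}]
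We may assume that $K$ is connected. The group splits over some $k'((t^{1/e}))$ with $e$ prime to the characteristic. So it comes from a group $G$ over $F=k(t)$ as in \S\ref{ss:goal}, unramified outside $0$ and $\infty$. Fix another place $v_0$ that splits in $X'$, and an integer $N\geq1$.

For $m>N$, weak approximation gives a separable extension $F_m/F$ of degree $m$ with the following behavior. It is totally ramified at $\infty$ and totally split at $v_0$. At $0$ it is the product of $N$ copies of $k((t))$ and one totally ramified field. Let $Y$ be its curve and $y_1,\dots,y_N$ the $N$ places just mentioned. Let $y',y''$ be the remaining places over $0$ and $\infty$, and let $v,w$ be two places over $v_0$.

Impose the first congruence subgroup with trivial character at $y'$ and $y''$, and the condition of Example \ref{ex:Kl} at $w$. Their contribution to \eqref{eq:dim} is at most a constant $c$ independent of $N$ and $m$. Put $\mathsf G=G(k((t)))^N\times G(F_{v_0})$, the group at $y_1,\dots,y_N,v$. Let $\mathcal A_m$ be the space of square integrable automorphic functions for $F_m$ that satisfy these three conditions and are unramified at all other places except $y_1,\dots,y_N,v$. By Example \ref{ex:Kl}, $\mathcal A_m$ is a discrete sum of local components of cuspidal representations.

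We claim that $L^2(\mathsf G)$ is weakly contained in $\bigoplus_m\mathcal A_m$. Let $\gamma\in G(F_m)$ lie in a fixed compact subset of $\mathsf G$, and in the level groups elsewhere. Its matrix entries are functions of bounded degree on the splitting cover of $Y$. That curve has at least $m$ points over a fixed finite field, so its gonality tends to infinity. For large $m$ the entries are therefore constant, and the congruence at $y'$ forces $\gamma=1$. Thus the formation of Poincar\'e series is an isometry, up to a scalar, on functions supported in a given compact subset of $\mathsf G$, once $m$ is large. This proves the claim.

Let $\tau_0$ be a tempered unramified representation of $G(F_{v_0})$. By the claim, $\tau^{\boxtimes N}\boxtimes\tau_0$ is a limit, in the unitary dual of $\mathsf G$, of constituents of the $\mathcal A_m$. Containing a given character of a compact open subgroup is an open condition, and the cuspidal support is continuous \cite{Ta}. So for some $m$ there is a cuspidal representation $\pi$ with the following properties:
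\begin{itemize}
\item it is typical for the cuspidal datum with $(K,\chi)$ at every $y_i$ and the above conditions at $y',y'',w$;
\item the cuspidal support of each $\pi_{y_i}$ is a small twist of that of $\tau$;
\item its adjoint Satake parameter at $v$ has weights in $(-\frac14,\frac14)$.
\end{itemize}
Apply \eqref{eq:GOS}, Lemma \ref{l:weights}, Proposition \ref{p:H1} and \eqref{eq:dim} to a parameter $\sigma$ of $\pi$. We get
\[
(2g_Y-2)\dim\GG+Na(\tau)\le h^1(\sigma)\le(2g_Y-2)\dim\GG+Nd(K)+c.
\]
Now let $N$ tend to infinity.
\end{proof}

\subsection{Local components of cuspidal data}\label{ss:almost}

\begin{prop}\label{p:almost}
Let the datum be cuspidal. There is a finite extension $k_0/k$ such that the following holds over every finite field $k'\supset k_0$, at every place $x$ over $S$. Each irreducible $\pi_x$ in the $G(F_x)$-span of $C(k')$ embeds in some $\Ind_P^G(\tau\otimes\eta)$, with $\tau$ tempered and $\eta$ small.
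\end{prop}
\begin{proof}
Enlarge $k$ so that $S$ and its preimage in $X'$ consist of rational points, and the objects of \S\ref{s:cusp} are defined over $k$. Put $q=|k'|$. Let $\lambda$ be a dominant cocharacter of the maximal split torus at $x$, and let $l(\lambda)=\dim K_Dt^\lambda K_D/K_D$. The operators $T_\lambda=q^{-l(\lambda)/2}[K_Dt^\lambda K_D]$ satisfy $T_\lambda^m=T_{m\lambda}$, by the Iwahori factorization.

Let $\mathcal V$ be the span of the trace functions of all cuspidal complexes on $\cY_D$ defined over $k'$. It consists of functions on $\cU(k')$. It is stable under the Hecke algebra at $x$ and contains $C(k')$, so it contains a copy of $\pi_x^{K_D}$. We first bound the eigenvalues of $T_\lambda$ on $\mathcal V$.

Put $e=\dim\cY_D$ and $l=l(m\lambda)$. The correspondence of $T_{m\lambda}$ is smooth of dimension $e+l$ and quasi-finite over $\Iso$. Let $\Phi$ be the $!$-direct image of $\Ql[e+l](l/2)$. It is invariant, lies in perverse degrees $\le0$, and has weights $\le e$. Up to sign, the trace function of $h_!\Phi$ is the integral kernel of $T_{m\lambda}$.

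Since $h$ is affine, $h_*\Phi$ lies in perverse degrees $\le0$. By Proposition \ref{p:boundary}, the truncation ${}^p\tau_{>0}h_!\Phi$ is therefore negligible. So $T_{m\lambda}$ acts on $\mathcal V$ through the trace function of ${}^p\tau_{\le0}h_!\Phi$. This complex has weights $\le e$, and its stalks on $\cU^2$ lie in degrees bounded above independently of $m$. Hence $T_\lambda^m$ has operator norm at most $C_mq^c$ for the supremum norm on $\mathcal V$. Here $C_m$ is independent of $k'$, and $c$ is independent of both $m$ and $k'$. Given $\epsilon>0$, take $m>c/\epsilon$. For large $q$, all eigenvalues of $T_\lambda$ on $\mathcal V$ then have absolute value at most $q^\epsilon$.

By the Langlands classification \cite{Re}, $\pi_x$ embeds in $\Ind_P^G(\tau\otimes\eta)$, where $P=MN$ is standard, $\tau$ is tempered, and $\eta$ is real and in the negative chamber. The Iwasawa decomposition shows that $\tau^{K_D\cap M}\ne0$. By Frobenius reciprocity and Jacquet's lemma, $\pi_x^{K_D}$ surjects onto $(\tau\otimes\eta)^{K_D\cap M}$. For dominant $\lambda$ central in $M$, this surjection intertwines $T_\lambda$ with $t^\lambda$. Thus $1\le\eta(t^\lambda)\le q^\epsilon$. Apply this to fixed multiples of the fundamental coweights. For small $\epsilon$, it shows that $\eta$ is small.
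\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cusp}]
Choose $v\in U$ that splits in $X'$. Apply Proposition \ref{p:almost} after adding $v$ to $S$ with $K_v=L_v^+G$. At a place over $v$, it shows that the weights of $\Ad\,\sigma$ lie in $(-\frac14,\frac14)$. Proposition \ref{p:H1} then gives $h^1(\sigma)\le2d$.

At a place $x$ over $S$, take a component $\pi_x$ of the representation generated by $f$. It has a $(K_x,\chi)$-eigenvector and embeds in $\Ind_P^G(\tau\otimes\eta)$. The restriction of this induced representation to a compact open subgroup does not depend on $\eta$. So some irreducible summand $\tau'$ of $\Ind_P^G\tau$ has such an eigenvector, and $\tau'$ is tempered. Lemma \ref{l:weights} and Theorem \ref{th:local} give $a_x(\Ad\,\sigma)=a(\tau')\le d(K_x)$.
\end{proof}

\section{Rigid objects}\label{s:rigid}

In \S\ref{ss:ss} we show that the inequalities become equalities for rigid data. In \S\ref{ss:reduction} we deduce Theorem \ref{th:main}.

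\subsection{Semisimple groups}\label{ss:ss}

\begin{theorem}\label{th:ss}
Let the datum be rigid. Let $\sigma$ be a parameter of the datum, or the eigenvalue of a nonzero twisted Hecke eigensheaf for $\mathrm{Rep}(H)$. Then $h^i(\sigma)=0$ for all $i$, and $a_x(\Ad\,\sigma)=d(K_x)$ for all $x\in S$.
\end{theorem}

Under these hypotheses there is a relevant point, so $d=0$ by Corollary \ref{c:ext}. We need three lemmas.

\begin{lemma}\label{l:split}
Each simple $\psi$-twisted perverse sheaf $A$ has only one nonzero stalk. Moreover $\cD=\bigoplus_AA^\vee\boxtimes A$, where $A^\vee$ is the Verdier dual.
\end{lemma}
\begin{proof}
The map $\Delta_\cY$ is affine. So Theorem \ref{th:clean} shows that $\cD$ is perverse and pure, hence semisimple. A simple summand is the intermediate extension of an irreducible local system on a pair of relevant points, so it is an external product. The stalk of $\cD$ at $(E,E')$ vanishes unless $E\cong E'$. Hence both factors have only one nonzero stalk. The stalk at $(E,E)$ is a shift of $\bigoplus_\varrho\varrho^\vee\boxtimes\varrho$, where $\varrho$ runs over the irreducible representations of $\pi_0(\Aut_\cY E)$ on which $C$ acts by $\psi$. So each $A$ occurs exactly once.
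\end{proof}

Consequently, every kernel $M=\cD\circ M\circ\cD$ over $T$ has a functorial decomposition
\begin{equation}\label{eq:blocks}
M=\bigoplus_{A,A'}M_{A,A'}\boxtimes A^\vee\boxtimes A',
\end{equation}
with $M_{A,A'}$ a complex on $T$. Its integral over the graph of Frobenius is $\bigoplus_AM_{\Fr^*A,A}$.

\begin{lemma}\label{l:bc}
For every sufficiently divisible extension $k'/k$, the semisimplification of $\sigma:\Pi\to H$ is the restriction of a parameter of the datum over $k'$.
\end{lemma}
\begin{proof}
Suppose that $A$ is fixed by the Frobenius of $k'$. Then the complexes $(\cD_W)_{A,A}$ form a direct summand of the system $\cH_W$ over $k'$, and they do not depend on $k'$. For trivial $W$ this summand is a line in $C(k')$, and $C(k')$ is the direct sum of these lines. The excursion operators for $H$ attached to elements of $\Pi$ use only functoriality, fusion and the monodromy on $U^I_{\kbar}$. So they act on the line by a character $\nu_A$ that does not depend on $k'$.

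If $\sigma$ is a parameter, its character is therefore some $\nu_A$. Suppose instead that $\sigma$ is the eigenvalue of $B=\bigoplus B_A\otimes A$, and choose $A$ with $B_A\ne0$. Then $(\cD_W)_{A,A}\otimes B_A$ is a summand of $W_\sigma\otimes B_A$, compatibly with functoriality and fusion. So again the character of $\sigma$ is $\nu_A$.

Whenever the Frobenius of $k'$ fixes $A$, the $\nu_A$-eigenspace in $C(k')$ is nonzero. It contains a joint eigenvector of all excursion operators. The character determines a semisimple homomorphism up to conjugacy \cite[Proposition 11.7]{VL}, which completes the proof.
\end{proof}

\begin{lemma}\label{l:irr}
Every parameter $\sigma$ of the datum has $h^0(\sigma)=0$.
\end{lemma}
\begin{proof}
Let $V$ be a representation of $H$, and put $W=V\boxtimes V^*$. Push $\cS_W|_{U\times\{u\}}$ forward to $\Iso$. Let $\overline\Phi$ be its intermediate extension over $X\times\{u\}$, and put $M=(h_!\overline\Phi)_\psi$. The complex $\overline\Phi$ is pure and invariant, so $M$ is pure by Theorem \ref{th:clean}.

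Near $S$ the two legs are distinct. So $\overline\Phi$ is the convolution, in either order, of the intermediate extension for $V$ with the Satake sheaf for $V^*$ at $u$. The four maps $e_J$ are thus defined on $M$. They all vanish: since $d=0$, the class $c_1(\cL)$ acts by zero on $\cD$, hence on every kernel. The construction of Lemma \ref{l:casimir} lifts their alternating sum to a class supported at $u$, which can be computed over $U$. Therefore $[u]\Omega=0$ on $M$, over the complete curve $X$.

Integrate over the graph of Frobenius. By \eqref{eq:blocks} and purity, we obtain a direct sum of shifted simple perverse sheaves on $X$ extending $\cH_W|_{U\times\{u\}}$. So $H_W$ is semisimple for the first copy of $\Pi$, and its invariants give a constant direct summand on $X$. Let $p$ be the projector onto these invariants. Since $[u]\ne0$ in $H^2(X)$, we get $p\Omega p=0$ on $H_W$.

Now let $p$ denote the projector of $V$ onto the invariants of the geometric monodromy group $\mathsf M\subset H$ of $\sigma$. Write $\Omega=\sum X_a\otimes X_a$. Apply Lemma \ref{l:transfer} to the vector created from $f$ by the coevaluation, and then evaluate. This gives $\sum_a\mathrm{Tr}(pX_apX_a)=0$.

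Choose a compact form of $H$ containing one of $\mathsf M$, and an invariant Hermitian metric on $V$. Then $p$ is Hermitian. Since $\kappa$ is positive definite, we can take the $X_a$ to be a Hermitian basis of $\dg$. The sum is then $\sum\|pX_ap\|^2$, so $p\,\dg\,p=0$.

Thus every element of $\dg^{\mathsf M}$ kills $V^{\mathsf M}$, for every $V$. The reductive group $\mathsf M$ is the stabilizer of a vector in some $V$. So $\dg^{\mathsf M}$ lies in the center of $\mathrm{Lie}\,\mathsf M$, which is zero by \cite[1.3.9]{De}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ss}]
By Lemmas \ref{l:bc} and \ref{l:irr}, the semisimplification of $\sigma|_\Pi$ has finite centralizer. So $\sigma|_\Pi$ is irreducible, and we may assume that $\sigma$ is a parameter over a field to which Theorem \ref{th:cusp} applies. We have $h^0(\sigma)=h^2(\sigma)=0$ and $d=0$. Subtracting \eqref{eq:dim} from \eqref{eq:GOS} gives
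\[
h^1(\sigma)+\sum_{x\in S}\deg(x)\bigl(d(K_x)-a_x(\Ad\,\sigma)\bigr)=0 .
\]
Every term is nonnegative, so every term vanishes.
\end{proof}

\subsection{Reductive groups}\label{ss:reduction}
Let $G$ now be reductive with center $Z$. We use the notation of \cite[\S2.6]{Yun}, except that the geometric central character is written $\mathcal E$. Choose $\mathbf K_S^+$ to be a deep Moy--Prasad subgroup, and put $\mathbf B=\Bun_{\mathcal Z}^\natural(\mathbf K^+_{Z,S})$. The group
\[
\mathbf M=(\mathbf B\times\mathbf L_S)/\mathbf L_{Z,S}
\]
acts on $\Bun^+$. The isomorphism $\iota_S$ descends $\mathcal E\boxtimes\cK_S$ to a character sheaf on $\mathbf M$, with trace function $\chi_{\mathbf M}$.

\begin{proof}[Proof of Theorem \ref{th:main}]
The representation $\pi$ is cuspidal \cite[Lemma 2.7.3]{Yun}. After an unramified twist, its central character has finite order. Let $f$ be a nonzero typical vector in Lafforgue's summand for the given parameter, viewed as a function on $\Bun^+(k)$. Choose $g\in G(\AA_F)$ with $f(g)\ne0$.

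\emph{Step 1: we may assume that $f$ transforms under $\mathbf M(k)$ by $\chi_{\mathbf M}$.} The group $\mathbf M(k)$ acts on the stacks of shtukas, so it preserves Lafforgue's summands. Its quotient by the image of $Z(\AA_F)^\natural\times\mathbf L_S(k)$ is abelian. So we may replace $f$ by a component, nonzero at $g$, that transforms by $\chi_{\mathbf M}\varepsilon$ for a character $\varepsilon$ of this quotient.

Characters of the $k$-points of a commutative algebraic group correspond bijectively to commutative character sheaves \cite{CR}. The sheaf attached to $\varepsilon|_{\mathbf B(k)}$ is thus trivial on $\mathbf L_{Z,S}$, and we tensor $\mathcal E$ with it. What remains of $\varepsilon$ is a character of a subgroup of $H^1(k,\pi_0\mathbf L_{Z,S})$. We absorb it by changing $\iota_S$ by a character of $H^1(k,\pi_0\mathbf L_{Z,S})$. Neither change affects the restricted automorphic datum over any extension of $k$, so the new datum is weakly rigid. By \cite[Theorem 2.7.10]{Yun}, it has only finitely many $(\mathcal E,\cK_S)$-relevant $\Bun_{\mathcal Z}$-orbits.

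\emph{Step 2: restriction to $G_1=G^{\der}$.} Let $K_1$ be the neutral component of the intersection of $g\mathbf K_Sg^{-1}$ with the loop groups of $G_1$. Add to $S$ the places where $g$ is not integral, with the conjugated hyperspecial level. Conjugation does not change \eqref{eq:d}. Let $Z_0$ be the finite group of central sections of $G_1$ lying in $K_1$. The character sheaf on $\mathbf M$ pulls back to $K_1/Z_0$. This gives a datum for $G_1$, for which the map $\beta:h\mapsto hg$ to $\Bun^+$ is equivariant.

This datum is rigid. Indeed, $Z\to G/G_1$ is an isogeny, and by definition each $\mathbf K_x$ is generated by its central and derived parts. So the induced map on stacks of bundles with level structure is invertible up to multiplication by a positive integer, as in the proof of \cite[Lemma 2.7.8]{Yun}. It therefore has finite kernel on isomorphism classes and finite cokernel on automorphism groups. It follows that only finitely many points for $G_1$ map to each $\Bun_{\mathcal Z}$-orbit, and that their stabilizers have finite index in the stabilizers under $\mathbf M$. So relevant points map to relevant orbits, with finite fibers.

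The function $f\circ\beta$ is nonzero and lies in $C(k)$. Lafforgue's parameters are compatible with restriction to $G_1$ \cite[Proposition 12.5]{VL}. So $\Ad^{\der}\cF_\pi$ is the adjoint of a parameter of this rigid datum, and Theorem \ref{th:ss} applies.

Finally, consider the situation of \cite[Theorem 4.4.2]{Yun}, where the finiteness obtained in Step 1 is assumed. Enlarge $k$, and let $g$ represent the relevant orbit in a given component. Step 2 gives a rigid datum for $G_1$. The pullback under $\beta$ of Yun's sheaf on this component is a nonzero Hecke eigensheaf for $\mathrm{Rep}(H)$ with the same adjoint eigenvalue; see \cite[Lemma 4.3.3(6)]{Yun}. Theorem \ref{th:ss} applies again.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Beh} K. Behrend, \emph{Semi-stability of reductive group schemes over curves}, Math. Ann. 301 (1995).
\bibitem{BK} M. Brion, S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
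\bibitem{BLS} M. Burger, J.-S. Li, P. Sarnak, \emph{Ramanujan duals and automorphic spectrum}, Bull. AMS 26 (1992).
\bibitem{Chen} L. Chen, \emph{Deligne--Lusztig duality on the moduli stack of bundles}, arXiv:2008.09348.
\bibitem{CR} C. Cunningham, D. Roe, \emph{Commutative character sheaves and geometric types for supercuspidal representations}, Ann. H. Lebesgue 4 (2021).
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{Fa} J. F\ae rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.
\bibitem{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{GHS} W. T. Gan, M. Harris, W. Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R. Beuzart-Plessis, arXiv:2109.07737.
\bibitem{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.
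\bibitem{HNY} J. Heinloth, B. C. Ng\^o, Z. Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).
\bibitem{HII} K. Hiraga, A. Ichino, T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. AMS 21 (2008).
\bibitem{JY} K. Jakob, Z. Yun, \emph{Euphotic representations and rigid automorphic data}, arXiv:2008.04029.
\bibitem{LL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem{VL} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. AMS 31 (2018).
\bibitem{LZ} V. Lafforgue, X. Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.
\bibitem{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.
\bibitem{LW} S. Liu, Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.
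\bibitem{MV} I. Mirkovi\'c, K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem{Re} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, SMF, 2010.
\bibitem{ST} W. Sawin, N. Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. AMS 34 (2021).
\bibitem{Sch} S. Schieder, \emph{Geometric Bernstein asymptotics and the Drinfeld--Lafforgue--Vinberg degeneration for arbitrary reductive groups}, arXiv:1607.00586.
\bibitem{Sun1} S. Sun, \emph{$L$-series of Artin stacks over finite fields}, Algebra Number Theory 6 (2012).
\bibitem{Sun2} S. Sun, \emph{Decomposition theorem for perverse sheaves on Artin stacks over finite fields}, Duke Math. J. 161 (2012).
\bibitem{Ta} M. Tadi\'c, \emph{Geometry of dual spaces of reductive groups (non-archimedean case)}, J. Analyse Math. 51 (1988).
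\bibitem{JW} J. Wang, \emph{On an invariant bilinear form on the space of automorphic forms via asymptotics}, arXiv:1609.00400.
\bibitem{ZW} Z. Wang, \emph{Diagonal cycles on Shtukas and the adjoint $L$-function}, arXiv:2607.25237.
\bibitem{XY} D. Xu, L. Yi, \emph{Frobenius structure on rigid connections and arithmetic applications}, arXiv:2603.09252.
\bibitem{Xue} C. Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.
\bibitem{YunEpi} Z. Yun, \emph{Epipelagic representations and rigid local systems}, arXiv:1401.7647.
\bibitem{Yun} Z. Yun, \emph{Rigidity in automorphic representations and local systems}, arXiv:1405.3035.
\end{thebibliography}

\end{document}
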